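\documentclass[12pt]{amsart}
\usepackage{latexsym, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\def\p{\partial}

\begin{document}

\title{Pinching and non-rigidity of negatively curved Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\geq 4$ there are closed Einstein manifolds whose sectional curvature is arbitrarily close to $-1$ and which are not homotopy equivalent to any locally symmetric space. In fact, the pinching constants of closed negatively curved Einstein $n$-manifolds are dense in $[1,\infty)$. The metrics are limits of the Ricci flow on smoothed hyperbolic cone manifolds. We also construct almost quarter-pinched compact K\"ahler--Einstein orbifolds which are not ball quotients.
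\end{abstract}

\maketitle

\section{Introduction}

A pinching theorem asserts that a manifold whose curvature is close to that of a model space also carries the geometry of the model. Gromov and Thurston \cite{GT} discovered that there is no such theorem for closed manifolds of curvature close to $-1$ in dimensions $n\geq4$. Their metrics come from a cut-off construction and satisfy no equation. This paper studies what happens when the Einstein equation is imposed as well.

Suppose that $(M^n,g)$ is a closed manifold with sectional curvature $K<0$. Its pinching constant is
$$
P(g)=\frac{\min K}{\max K}\in[1,\infty).
$$
Einstein metrics will be normalized so that the tensor
$$
E=Ric+(n-1)g
$$
vanishes. The question is whether there is a gap: must a closed Einstein manifold with $P(g)<1+\epsilon(n)$ be hyperbolic?

Several rigidity theorems point towards a gap. In positive curvature, Berger \cite{Be} proved that a sufficiently pinched Einstein metric has constant curvature. Koiso \cite{Ko} proved that negatively curved Einstein metrics on closed manifolds of dimension at least three cannot be deformed. By Besson, Courtois and Gallot \cite{BCG}, a closed hyperbolic $4$-manifold has no other Einstein metric. In the noncompact setting, Hu, Qing and Shi \cite{HQS} proved that, for $n\geq5$, a complete manifold with $Ric\geq-(n-1)g$ is hyperbolic space if it has an essential set, is simply connected at infinity, and has curvature tending to $-1$ at an exponential rate greater than $2$.

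The known examples are also consistent with a gap. Closed negatively curved Einstein manifolds that are not locally symmetric were constructed by Fine and Premoselli \cite{FP} for $n=4$ and by Hamenst\"adt and J\"ackel \cite{HJ2} for all $n\geq4$. They are branched covers of hyperbolic manifolds. Along the branching locus the Einstein metric is close to a model determined by the degree, which keeps $P(g)$ away from $1$. The K\"ahler--Einstein examples of Guenancia and Hamenst\"adt \cite{GH} have $P(g)\geq4$, like all negatively curved K\"ahler metrics in complex dimension at least two. To our knowledge the question was open in every dimension $n\geq4$. Our first result answers it.

\begin{theo}\label{main}
Let $n\geq4$ and $\epsilon>0$. Then there are infinitely many homotopy types of closed $n$-manifolds which carry an Einstein metric with
$$
-1-\epsilon\leq K\leq-1+\epsilon,
$$
and which are not homotopy equivalent to any closed locally symmetric space.
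\end{theo}

The restriction on $n$ is necessary, since Einstein metrics in dimensions $2$ and $3$ have constant curvature. Our second result says that there is no gap at any other value either.

\begin{theo}\label{dense}
Let $n\geq4$ and $1\leq P_1<P_2$. Then there are infinitely many homotopy types of closed $n$-manifolds which carry a negatively curved Einstein metric with $P_1<P(g)<P_2$, and which are not homotopy equivalent to any closed locally symmetric space.
\end{theo}

The analytic step follows an idea of \cite{HQS}. There the normalized Ricci flow, which in our notation is
\begin{equation}\label{flow}
\p_tg=-2E,
\end{equation}
is used to dispense with hypotheses on the derivatives of curvature. The flow supplies derivative bounds of order $t^{-1/2}$ while moving the metric very little. One plays these two facts against each other and transfers information between the two metrics by compactness. We combine this device with Koiso's inequality, which allows us to continue it for all time.

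\begin{theo}\label{stability}
Given $n\geq3$, $0<\kappa\leq\Lambda$, $\iota>0$ and $\delta>0$, there is $\epsilon>0$ with the following property. Suppose that $(M^n,g)$ is closed, has injectivity radius at least $\iota$, and satisfies
$$
-\Lambda\leq K\leq-\kappa,\qquad \int_M|E|^2\,d\vol\leq\epsilon^2.
$$
Then the solution of \eqref{flow} starting at $g$ exists for all time and converges smoothly to an Einstein metric $g_\infty$ with
$$
|g_\infty-g|_g\leq\delta,\qquad -\Lambda-\delta\leq K(g_\infty)\leq-\kappa+\delta.
$$
\end{theo}

Convergence theorems of this kind go back to Min-Oo \cite{Mi} and Ye \cite{Ye}. The closest statement is Theorem 1 of \cite{HJ1}, which extends unpublished work of Tian. It also needs no volume bound and allows a weighted $L^2$ norm, but it assumes curvature close to $-1$ and a bound on $\nabla Ric$.

We apply Theorem \ref{stability} to smoothings of hyperbolic cone manifolds of angle $2\pi\alpha$, where $\alpha>1$ is an arbitrary rational number. Several ingredients here are borrowed. Producing such angles by regluing the wedges of a manifold with dihedral symmetry is due to \cite{GT}, and angles close to $2\pi$ were used by Kapovich \cite{Ka} to construct convex projective structures. The local Einstein model is that of \cite{FP}. The plan of lengthening the collar while keeping the singular set bounded is from \cite{HJ2}, where it is carried out for branched covers by subgroup separability. What we add is a construction that achieves this for every rational angle, by elementary congruence conditions, and a proof that the resulting manifolds are not locally symmetric.

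Changing the order of a rotation also works in complex hyperbolic geometry.

\begin{theo}\label{kahler}
Let $n\geq2$ and $\epsilon>0$. Then there is a compact K\"ahler--Einstein orbifold of complex dimension $n$ with $-4-\epsilon\leq K\leq-1+\epsilon$, after scaling, whose universal cover is a manifold not biholomorphic to the ball.
\end{theo}

Deraux and Seshadri \cite{DS} showed that almost quarter-pinched compact K\"ahler manifolds have Chern ratios close to those of ball quotients. Theorem \ref{kahler} does not decide whether such manifolds must be ball quotients, because we do not know whether our orbifolds have finite manifold covers. The branched covers of \cite{ST} used in \cite{GH} give only integer values of $\alpha$.

In \S2 we smooth cone singularities and recall Koiso's inequality. The cone manifolds are constructed in \S3, and Theorem \ref{stability} is proved in \S4. In \S5 we prove Theorems \ref{main}, \ref{dense} and \ref{kahler}.

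\section{Preliminary estimates}

Let $n\geq4$, $\alpha>1$, and let $(\Sigma^{n-2},g_\Sigma)$ be hyperbolic. For a positive function $V(u)$ put
$$
g_V=\frac{du^2}{V}+V\,d\theta^2+u^2g_\Sigma,\qquad\theta\in\mathbb R/2\pi\alpha\mathbb Z.
$$
The curvature operator of this doubly warped product is diagonal in the obvious frame. Its eigenvalues are
\begin{equation}\label{eigen}
-\frac{V''}{2},\qquad-\frac{V'}{2u},\qquad-\frac{1+V}{u^2},
\end{equation}
on the $(u,\theta)$-plane, on the mixed planes, and on planes tangent to $\Sigma$, respectively. For $V=u^2-1$ and $u=\cosh r$, the metric is hyperbolic with cone angle $2\pi\alpha$ along $\{r=0\}$.

\begin{defi}
A \emph{cone manifold of angle $2\pi\alpha$ with collar $R$} is a closed connected $n$-manifold $Z$ with a nonempty closed submanifold $\Sigma$ of codimension two and a hyperbolic metric on $Z\setminus\Sigma$, such that a neighborhood of $\Sigma$ is isometric to $\{1\leq u<\cosh R\}$ with the metric $g_{u^2-1}$. The singular set $\Sigma$ may be disconnected. The \emph{systole} of $Z$ is the infimum of the lengths of non-contractible loops.
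\end{defi}

The function $\mu\mapsto\sqrt{1+\mu}\,\big/\big(1-\frac{n-3}2\mu\big)$ is an increasing bijection from $(0,\frac2{n-3})$ onto $(1,\infty)$. Let $\mu$ be the point where it equals $\alpha$, and set
\begin{equation}\label{Kpm}
K_-=-1-\tfrac{(n-2)(n-3)}2\,\mu,\qquad K_+=-1+\tfrac{n-3}2\,\mu<0.
\end{equation}
Both numbers tend to $-1$ as $\alpha\to1$. The ratio $K_-/K_+$ increases continuously from $1$ to $\infty$ as $\alpha$ runs through $(1,\infty)$.

\begin{lemm}\label{model}
Let $u_0=(1+\mu)^{-1/2}$, $a=\mu u_0^{n-1}$ and $V=u^2-1+au^{3-n}$. Then $g_V$ defines a smooth Einstein metric on $\{u\geq u_0\}\cong\mathbb R^2\times\Sigma$ with $K_-\leq K\leq K_+$. Both bounds are attained at every point of $\{u=u_0\}$.
\end{lemm}

\begin{proof}
Write $m=au^{1-n}$, so that $0<m\leq\mu$ for $u\geq u_0$. The eigenvalues \eqref{eigen} are
$$
-1-\tfrac{(n-2)(n-3)}2\,m,\qquad-1+\tfrac{n-3}2\,m,\qquad-1-m.
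$$
This gives the curvature bounds, and summing gives $Ric=-(n-1)g_V$. It also shows that $V'>0$ for $u\geq u_0$. Finally $V(u_0)=0$ and $V'(u_0)=2u_0(1-\frac{n-3}2\mu)=2/\alpha$. Thus $\theta$ has period $4\pi/V'(u_0)$, which is the condition for smoothness at $u=u_0$.
\end{proof}

For closed $\Sigma$ this model is asymptotically hyperbolic of order $n-1>2$. It escapes the rigidity theorem of \cite{HQS} only because it is not simply connected at infinity.

\begin{prop}\label{glue}
Let $Z$ be a cone manifold of angle $2\pi\alpha$ with collar $R$, systole at least $\iota$, and $\vol(\Sigma)\leq v$. If $R$ is large in terms of $n$ and $\alpha$, then $Z$ has a smooth metric $g$, invariant under all isometries of $Z$, such that
\begin{enumerate}
\item $g$ agrees with the metric of Lemma \ref{model} near $\Sigma$, on a tube whose radius does not depend on $R$;
\item $K_--Ce^{-(n-1)R}\leq K\leq K_++Ce^{-(n-1)R}$;
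\item $\int_Z|E|^2\leq Cv\,e^{-(n-1)R}$;
\item the injectivity radius of $g$ is at least $\iota/C$.
\end{enumerate}
Here $C$ depends only on $n$ and $\alpha$.
\end{prop}

\begin{proof}
Put $U=\cosh R$, and fix a cut-off function $\phi$ which is $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. Replace the collar by $\{u_0\leq u<U\}$ with the metric $g_V$, where
$$
V=u^2-1+a\,\phi(u/U)\,u^{3-n}.
$$
The new metric is Einstein outside $\{U/4\leq u\leq U/2\}$. In that region the eigenvalues \eqref{eigen} are $-1+O(U^{1-n})$. The volume form is $u^{n-2}\,du\,d\theta\,d\vol_\Sigma$, so the region has volume at most $CvU^{n-1}$. This proves (1)--(3).

Identify the two collars by a radial map which is the identity for $u\geq2$ and rescales the distance to $\Sigma$ linearly for $u\leq2$. This map commutes with isometries and is $C$-bi-Lipschitz. In negative curvature the injectivity radius is half the systole, so (4) follows.
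\end{proof}

We finish this section with the inequality of Koiso \cite{Ko}, in a form that does not assume the Einstein equation. For a symmetric $2$-tensor $h$ let $(\mathring Rh)_{ij}=R_{ikjl}h_{kl}$, with the sign chosen so that $\mathring Rg=Ric$.

\begin{lemm}\label{koiso}
If $(M^n,g)$ is closed and $K\leq-\kappa<0$, then
$$
\int_M\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)\geq(n-2)\kappa\int_M|h|^2.
$$
\end{lemm}

\begin{proof}
Integration by parts gives
$$
0\leq\int_M\Big(\tfrac12|\nabla_ih_{jk}-\nabla_jh_{ik}|^2+|\mathrm{div}\,h|^2\Big)
=\int_M\big(|\nabla h|^2-\langle\mathring Rh,h\rangle+\langle Ric\circ h,h\rangle\big).
$$
So the left side of the lemma is at least the integral of $-\langle\mathring Rh+Ric\circ h,h\rangle$. In a frame that diagonalizes $h$, with eigenvalues $h_i$, this integrand is
$$
-\tfrac12\sum_{i\neq j}K_{ij}(h_i+h_j)^2\geq\kappa\big((n-2)|h|^2+(\tr h)^2\big).\qedhere
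$$
\end{proof}

\section{Cone manifolds with long collars}

By Proposition \ref{glue}(3), we need collars that grow while the singular set stays bounded. We also keep track of some symmetries for use in \S5.

\begin{prop}\label{cones}
Let $n\geq4$ and let $\alpha>1$ be rational. Then there are $v,\iota>0$ and $n$-dimensional cone manifolds $Z_k$ of angle $2\pi\alpha$, with collars $R_k\to\infty$, such that
\begin{enumerate}
\item the singular set of $Z_k$ has volume at most $v$;
\item the systole of $Z_k$ is at least $\iota$;
\item for $0\leq j\leq n-2$, a group $T_j\cong(\mathbb Z/2)^j$ acts isometrically on $Z_k$ and fixes a singular point $o$, and the component $Z_k^{(j)}$ of its fixed set through $o$ has dimension $n-j$;
\item $Y_k=Z_k^{(n-4)}$ is a $4$-dimensional cone manifold of angle $2\pi\alpha$ with collar $R_k$, whose singular set has area at most $v$.
\end{enumerate}
\end{prop}

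Write $\alpha=p/q$ with $q\geq4$, not necessarily in lowest terms. The field $F=\mathbb Q(\cos\frac\pi q)$ is totally real and different from $\mathbb Q$. Let $\mathcal O$ be its ring of integers, and choose $\beta\in\mathcal O$ positive with all other conjugates negative. Consider the orthogonal sum $L=L_0\oplus L_1$, where $L_0=\mathcal O^{n-1}$ carries the form
$$
x_1^2+\dots+x_{n-2}^2-\beta x_0^2,
$$
and $L_1=\mathcal Oe_1\oplus\mathcal Oe_2$ carries the form with $\langle e_i,e_i\rangle=2$ and $\langle e_1,e_2\rangle=-2\cos\frac\pi q$. The form on $L$ has signature $(n,1)$, and its other conjugates are positive definite. Hence the group $\Gamma$ of isometries of $L$ preserving a sheet $\mathbb H^n$ of the hyperboloid acts on $\mathbb H^n$ discretely and cocompactly \cite{Bo}. The reflections
$$
r_i(x)=x-\langle x,e_i\rangle e_i,\qquad i=1,2,
$$
generate a dihedral group $D\subset\Gamma$ of order $2q$, which acts trivially on $L_0$.

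Fix a prime $\ell$ not dividing $2q$, and let $N_k\subset\Gamma$ be the principal congruence subgroup of level $\ell^k$. Define
$$
\Gamma_k=\big\{\gamma\in N_1:\ \gamma L_0\subset L_0+\ell^kL,\quad\gamma e_i\in e_i+\ell^kL\ \ (i=1,2)\big\}.
$$
Thus $\gamma\in\Gamma_k$ when its reduction modulo $\ell^k$ has the block form $A\oplus1$ with $A\equiv1$ modulo $\ell$. We have $N_k\subset\Gamma_k\subset\Gamma_1=N_1$, and $N_1$ is torsion free by Minkowski's lemma. The group $D$ normalizes $\Gamma_k$, so it acts on the closed hyperbolic manifold $M_k=\mathbb H^n/\Gamma_k$. Let $\Sigma_k\subset M_k$ be the fixed set of $D$, and put $\hat\Gamma_k=\Gamma_k\rtimes D$. The image $\bar s\in D$ of an element $s\in\hat\Gamma_k$ will be called its \emph{label}.

\begin{lemm}\label{arith}
\begin{enumerate}
\item Every $s\in\hat\Gamma_k$ of finite order satisfies $s\equiv\bar s$ modulo $\ell^k$. A finite subgroup of $\hat\Gamma_k$ injects into $D$, and its fixed set in $\mathbb H^n$ has the same dimension as that of its image.
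\item Given $R$, the following holds for large $k$. If two elements of $\hat\Gamma_k$ have the same label and have fixed points at distance at most $R$, then they are equal.
\item The covering $M_k\to M_1$ maps $\Sigma_k$ injectively into $\Sigma_1$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Finite subgroups inject into $D$ because $\Gamma_k$ is torsion free. In particular $s^{2q}=1$. Modulo $\ell^k$ we have $s=A\oplus\bar s$, where $A$ lies in the $\ell$-group of matrices congruent to $1$ modulo $\ell$. Since $A^{2q}=1$, we get $A=1$. For a finite subgroup $S$, the idempotents $|S|^{-1}\sum s$ and $|S|^{-1}\sum\bar s$ are therefore $\ell$-integral and congruent modulo $\ell$. They have the same rank, which gives the statement about dimensions.

(2) By (1), two such elements $s,s'$ satisfy $s's^{-1}\in N_k$, and $s's^{-1}$ moves some point by at most $2R$. By cocompactness, only finitely many conjugacy classes in $\Gamma$ have this last property. The groups $N_k$ are normal and decrease to $\{1\}$, so $s's^{-1}=1$ for large $k$.

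(3) A point of $\mathbb H^n$ lies over $\Sigma_k$ exactly when its stabilizer in $\hat\Gamma_k$ has order $2q$. This stabilizer is then also the full stabilizer in $\hat\Gamma_1$. Suppose that $x$ and $\gamma x$ both lie over $\Sigma_k$, with $\gamma\in\Gamma_1$. Conjugation by $\gamma$ carries one stabilizer to the other and preserves labels. By (1), $\gamma$ commutes with $D$ modulo $\ell^k$.

In particular $\gamma$ commutes modulo $\ell^k$ with $(2q)^{-1}\sum_{d\in D}d$, which is the projection onto $L_0$. So $\gamma L_0\subset L_0+\ell^kL$. Moreover $r_i\gamma e_i\equiv-\gamma e_i$, and the formula for $r_i$ gives $\gamma e_i\equiv c_ie_i$ for some $c_i\in\mathcal O$. Taking norms, $(c_i-1)(c_i+1)\equiv0$ modulo $\ell^k$. Since $c_i\equiv1$ modulo $\ell$, the factor $c_i+1$ is invertible modulo $\ell^k$. Hence $c_i\equiv1$ and $\gamma\in\Gamma_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cones}]
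{\bf Step 1: a manifold with corners.} The mirrors of the reflections in $\hat\Gamma_k$ cut $\mathbb H^n$ into convex chambers. Fix a point $o$ on the axis of $D$ which lies on the $x_0$-axis, and a closed chamber $\mathcal C$ containing $o$. Its stabilizer $\Theta$ in $\Gamma_k$ acts on it freely. The action is cocompact, because the chambers are locally finite and $\Gamma_k$ is cocompact. Put $W=\mathcal C/\Theta$.

By Lemma \ref{arith}(1), the stabilizer of any point fixes a subspace of codimension at most two. So $\mathcal C$ is locally a ball, a half-ball or a wedge, and $W$ is a compact hyperbolic manifold with corners of codimension two. Each face of $\mathcal C$ lies in the mirror of a reflection, whose label is a reflection of $D$. The group $\Theta$ preserves labels, so the faces of $W$ are labelled too. Two faces which meet at a corner have distinct labels $d,d'$, and the angle there is $\pi/m(d,d')$, where $m(d,d')$ is the order of $dd'$.

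Call a corner \emph{principal} if $m(d,d')=q$. The corner through $o$ is principal. The stabilizer of a principal corner of $\mathcal C$ contains an element with any given label. By Lemma \ref{arith}(2) there are $R_k\to\infty$ such that the axis of a principal corner is at distance more than $2R_k$ from every mirror not containing it. The $R_k$-neighborhoods of the principal corners of $W$ are therefore disjoint standard wedges of angle $\pi/q$. Each is topologically the product of the corner with a sector, because its two sides have different labels.

The natural map $W\to M_k$ sends the principal corners into $\Sigma_k$. On them it is at most $2q$-to-one, since $2q$ chambers meet along such an axis.

{\bf Step 2: regluing.} Consider the Coxeter group with one generator $t_d$ for each reflection $d\in D$, in which $t_dt_{d'}$ has order
$$
m'(d,d')=\begin{cases}p&\text{if }m(d,d')=q,\\ m(d,d')&\text{otherwise.}\end{cases}
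$$
This group is linear, hence residually finite (see \cite{Da}). So it has a finite quotient $G$ into which all the dihedral subgroups $\langle t_d,t_{d'}\rangle$ inject. Note that $G$ does not depend on $k$.

In $G\times W$, identify $(h,x)$ with $(ht_d,x)$ whenever $x$ lies on a face labelled $d$. Let $Z_k$ be the component of the quotient containing $[1,o]$, a point which we again call $o$. Two copies of $W$ meet along each face, and $2m'(d,d')$ copies meet along each corner. The total angle is thus $2\pi p/q$ at the principal corners and $2\pi$ at the others. Hence $Z_k$ is a cone manifold of angle $2\pi\alpha$ with collar $R_k$.

By Lemma \ref{arith}(3), the composition
\begin{equation}\label{proj}
Z_k\to W\to M_k\to M_1
\end{equation}
maps the singular set of $Z_k$ to the fixed closed manifold $\Sigma_1$ by a local isometry which is at most $2q|G|$-to-one. This proves (1).

{\bf Step 3: the systole.} Cover $\mathbb H^n$ by a $\Gamma$-invariant family of balls $B$ such that $\gamma B$ meets $B$ only if $\gamma$ fixes the center of $B$. By cocompactness, this cover has a Lebesgue number $\iota>0$, independent of $k$. A loop in $Z_k$ shorter than $\iota$ projects to $W$, and the projection lifts to a path in some $B\cap\mathcal C$. Every mirror meeting $B$ passes through its center, so $B\cap\mathcal C$ is a ball, a half-ball or a wedge. It embeds in $W$, and each component of its preimage in $Z_k$ is a topological ball. So the loop is contractible, which proves (2).

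{\bf Step 4: symmetries.} Let $T_j\subset\Gamma$ be generated by the sign changes of $x_1,\dots,x_j$. It normalizes $\Gamma_k$ and commutes with $D$. It fixes $o$ and acts trivially on the normal plane to the axis there, so it preserves $\mathcal C$. It therefore acts on $W$ preserving labels, and on $Z_k$ by $\tau[h,x]=[h,\tau x]$. Statement (3) can be read off at $o$.

If $T_j$ has a fixed point in one of the standard wedges of $W$, then it preserves both sides of that wedge, so it acts trivially on the sector factor. Thus $Y_k$ meets the collar in the product of the cone disc with a closed totally geodesic surface. Elsewhere $Y_k$ is totally geodesic in a hyperbolic manifold. The map \eqref{proj} is equivariant, so it sends that surface into the two-dimensional components of the fixed set of $T_{n-4}$ in $\Sigma_1$. This bounds its area, and (4) follows after enlarging $v$.
\end{proof}

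\section{Correction by the Ricci flow}

In this section $(M^n,g)$ is closed, with $-\Lambda\leq K\leq-\kappa$ and injectivity radius at least $\iota$. Constants depend only on $n,\kappa,\Lambda,\iota$ unless stated otherwise, and $\|\cdot\|$ denotes the $L^2$ norm. Let $g(t)$ solve \eqref{flow} with $g(0)=g$.

The evolution equation of the Ricci tensor gives $\p_tE=\Delta E+2\mathring RE-2E\circ E$. Taking into account the change of the metric, we obtain
$$
\p_t|E|^2=\Delta|E|^2-2|\nabla E|^2+4\langle\mathring RE,E\rangle,
$$
and hence
\begin{equation}\label{energy}
\frac d{dt}\|E\|^2=-2\int_M\big(|\nabla E|^2-2\langle\mathring RE,E\rangle\big)-\int_M(\tr E)|E|^2.
\end{equation}
The first lemma uses the smoothing property of the flow to pass from $\|E\|$ to a pointwise bound, with a loss that is integrable at $t=0$.

\begin{lemm}\label{interp}
Suppose that $|Rm|\leq\Lambda'$ and $\frac12g\leq g(t)\leq2g$ on $[0,t_1]$. Put $\tau=\min(t,1)$. Then for $0<t\leq t_1$,
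$$
|\nabla^jRm|\leq C_j\tau^{-j/2},\qquad\sup_M|E|\leq C\,\tau^{-\frac n{2(n+2)}}\,\|E\|^{\frac2{n+2}},
$$
where the constants also depend on $\Lambda'$.
\end{lemm}

\begin{proof}
The first estimate is Shi's \cite{Shi}. Let $e=\sup_M|E|$, so $e\leq C$. Since $|\nabla E|\leq C\tau^{-1/2}$, we have $|E|\geq e/2$ on a ball of radius $ce\sqrt\tau\leq1$. Balls of radius $r\leq1$ have volume at least $cr^n$ for $g$, and therefore for $g(t)$. Thus $\|E\|^2\geq c\,e^2(e\sqrt\tau)^n$.
\end{proof}

The second lemma transfers the curvature bounds of $g$ to a smoothed metric which is only $C^0$-close to it.

\begin{lemm}\label{transfer}
Let $(M_i,g_i)$ satisfy the hypotheses of this section, and let $x_i\in M_i$. Let $\hat g_i$ be metrics with $\sup|\hat g_i-g_i|_{g_i}\to0$ and $|\nabla^jRm(\hat g_i)|\leq C_j$ for all $j\geq0$. Then a subsequence of $(M_i,\hat g_i,x_i)$ converges smoothly to a pointed manifold with $-\Lambda\leq K\leq-\kappa$. If the $g_i$-balls of some fixed radius about $x_i$ are all isometric to one ball $B$, then the limit is isometric to $B$ near its base point.
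\end{lemm}

\begin{proof}
The metrics $\hat g_i$ have bounded curvature, and their unit balls have volume bounded below. So their injectivity radii are bounded below \cite{CGT}, and a subsequence converges smoothly. The limit is also the pointed Gromov--Hausdorff limit of $(M_i,g_i,x_i)$.

On balls of radius $\iota/4$, the metrics $g_i$ satisfy the triangle comparison inequalities for curvature at least $-\Lambda$ and at most $-\kappa$. These inequalities pass to the limit, and for a smooth metric they imply the corresponding bounds on sectional curvature. The last assertion holds because a distance preserving map between Riemannian manifolds of the same dimension is a smooth local isometry.
\end{proof}

Arguing by contradiction, we deduce the following. Given $\delta>0$ and constants $C_j$, there is $\eta>0$ such that every metric $\hat g$ with $|\hat g-g|_g\leq\eta$ and $|\nabla^jRm(\hat g)|\leq C_j$ for all $j$ satisfies
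\begin{equation}\label{close}
-\Lambda-\delta\leq K(\hat g)\leq-\kappa+\delta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{stability}]
We may assume that $\delta\leq\kappa/4$. By the doubling time estimate, there are $t_0\in(0,1]$ and $\Lambda'$ such that the flow exists and satisfies the hypotheses of Lemma \ref{interp} on $[0,t_0]$. On this interval \eqref{energy} gives $\frac d{dt}\|E\|^2\leq C\|E\|^2$, so $\|E\|\leq C\epsilon$. Put $\epsilon'=\epsilon^{2/(n+2)}$. The pointwise bound of Lemma \ref{interp} is integrable in $t$, and we get
\begin{equation}\label{short}
|g(t_0)-g|_g\leq C\epsilon',\qquad\sup_M|E(t_0)|\leq C\epsilon'.
\end{equation}
For small $\epsilon$, it follows that \eqref{close} holds for $g(t_0)$.

Let $t^*$ be the supremum of the times $t_1\geq t_0$ such that the flow exists on $[0,t_1]$ and satisfies, on $[t_0,t_1]$,
\begin{equation}\label{boot}
-\Lambda-2\delta\leq K\leq-\kappa+2\delta,\qquad\tfrac12g\leq g(t)\leq2g,\qquad|\tr E|\leq\tfrac\kappa2.
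\end{equation}
Then $t^*>t_0$ for small $\epsilon$. On $[t_0,t^*)$ we have $K\leq-\kappa/2$, so Lemma \ref{koiso} and \eqref{energy} yield
$$
\frac d{dt}\|E\|^2\leq-(n-2)\kappa\|E\|^2+\tfrac\kappa2\|E\|^2\leq-\tfrac\kappa2\|E\|^2.
$$
By Lemma \ref{interp}, on $[t_0,t^*)$ we then have
\begin{equation}\label{decay}
|\nabla^jRm|\leq C_j,\qquad\sup_M|E|\leq C\epsilon'e^{-\frac{\kappa(t-t_0)}{2(n+2)}},
\end{equation}
with constants independent of $t^*$. Integrating in time and using \eqref{short} gives $|g(t)-g|_g\leq C\epsilon'$.

Now choose $\epsilon$ so small that \eqref{close} applies to all these metrics and that the last two conditions in \eqref{boot} hold with a definite margin. Then all of \eqref{boot} holds with a margin on $[t_0,t^*)$. Since the flow continues as long as its curvature is bounded, $t^*=\infty$.

Interpolating between the two estimates in \eqref{decay} shows that every derivative of $E$ decays exponentially. So $g(t)$ converges smoothly to a metric $g_\infty$ with $E=0$. This metric satisfies \eqref{close}, and $|g_\infty-g|_g\leq C\epsilon'\leq\delta$ for small $\epsilon$.
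\end{proof}

\section{Non-rigidity theorems}

We first combine the smoothing of \S2 with the flow.

\begin{prop}\label{einstein}
Fix $n\geq4$ and $\alpha>1$. Let $Z_k$ be $n$-dimensional cone manifolds of angle $2\pi\alpha$ with collars $R_k\to\infty$, with singular sets of bounded volume, and with systoles bounded below. Then for large $k$ there are Einstein metrics $\hat g_k$ on $Z_k$ such that
$$
\min K(\hat g_k)\to K_-,\qquad\max K(\hat g_k)\to K_+,\qquad\vol(\hat g_k)\to\infty.
$$
\end{prop}

\begin{proof}
Let $g_k$ be the metrics of Proposition \ref{glue}. For any small $\delta>0$, Theorem \ref{stability} applies to $g_k$ for large $k$, with $\Lambda=-K_-+\delta$ and $\kappa=-K_+-\delta$. Let $\hat g_k$ be the limit of the flow. As $\delta$ is arbitrary, we have $\sup|\hat g_k-g_k|_{g_k}\to0$, and the curvature of $\hat g_k$ lies in $[K_--o(1),K_++o(1)]$.

By \eqref{decay}, the derivatives of $Rm(\hat g_k)$ are uniformly bounded. Apply Lemma \ref{transfer} with base points on the singular sets. Every limit is isometric near its base point to the metric of Lemma \ref{model} near a point of $\{u=u_0\}$, where both $K_-$ and $K_+$ are attained. This gives the first two limits. The third holds because the collars have volume tending to infinity.
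\end{proof}

To exclude locally symmetric spaces we realize finite symmetries by Mostow rigidity, as in \cite{GT}, and use them to reduce to dimension four. There we need the following form of the uniqueness theorem of \cite{BCG}.

\begin{lemm}\label{four}
Suppose that a closed Einstein $4$-manifold $Y$ with $Ric=-3g$ is homotopy equivalent to a closed hyperbolic manifold $Y_0$. Then $g$ is hyperbolic.
\end{lemm}

\begin{proof}
We may pass to orientable covers. By \cite{BCG} and Bishop's inequality, a metric with $Ric\geq-3g$ on a closed $4$-manifold with a degree one map to $Y_0$ has volume at least $\vol(Y_0)$. On the other hand, the Gauss--Bonnet formula gives
$$
24\vol(Y)+\int_Y|\mathrm{Weyl}|^2=32\pi^2\chi(Y)=24\vol(Y_0).
$$
So the Weyl tensor vanishes.
\end{proof}

\begin{prop}\label{notsym}
For large $k$, the manifold $Z_k$ of Proposition \ref{cones} is not homotopy equivalent to a closed locally symmetric space.
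\end{prop}

\begin{proof}
Give $Z_k$ the negatively curved metric $g_k$ of Proposition \ref{glue}. The groups $T_j$ preserve it, so $Y_k$ is totally geodesic and $\pi_1(Y_k)$ injects into $\pi_1(Z_k)$. The systoles of the cone manifolds $Y_k$ are therefore bounded below. By Proposition \ref{cones}(4), we can apply Proposition \ref{einstein} in dimension four. For large $k$ it gives an Einstein metric of nonconstant curvature on $Y_k$. By Lemma \ref{four}, $Y_k$ is not homotopy equivalent to a closed hyperbolic manifold.

Suppose that $Z_k$ is homotopy equivalent to a closed locally symmetric space $X/\pi$, where $\pi=\pi_1(Z_k,o)$. Then $X$ is contractible, $n$-dimensional and Gromov hyperbolic. So it is a rank one symmetric space of noncompact type. The group $T_j$ acts on $\pi$ by automorphisms. By Mostow rigidity \cite{Mo}, each automorphism is conjugation by a unique isometry of $X$. This gives an isometric action of $T_j$ on $X$ which induces the given action on $\pi$. The lift of $T_j$ to the universal cover $\tilde Z_k$ fixing a point over $o$ has the same property.

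Let $H$ be either $X$ or $\tilde Z_k$. The fixed set $H^{T_j}$ is a nonempty, contractible, totally geodesic submanifold. Since $\pi$ acts freely, for $x\in H^{T_j}$ and $\gamma\in\pi$ we have $\gamma x\in H^{T_j}$ if and only if $\gamma$ lies in the subgroup $\pi^{T_j}$ fixed by $T_j$. Hence $H^{T_j}/\pi^{T_j}$ is a component of the fixed set of $T_j$ in the closed manifold $H/\pi$. It follows that
$$
X^{T_j}/\pi^{T_j}\qquad\text{and}\qquad Z_k^{(j)}
$$
are closed aspherical manifolds with the same fundamental group. They are homotopy equivalent, and in particular $\dim X^{T_j}=n-j$.

Taking $j=1$, we see that $X$ contains a totally geodesic hypersurface. Among rank one spaces only real hyperbolic space does so. Taking $j=n-4$, we then see that $Y_k$ is homotopy equivalent to a closed hyperbolic $4$-manifold, a contradiction.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{dense}]
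By \eqref{Kpm} we can choose a rational $\alpha>1$ such that $|K_\pm+1|<\epsilon$ for Theorem \ref{main}, or such that $P_1<K_-/K_+<P_2$ for Theorem \ref{dense}. Let $Z_k$ be given by Proposition \ref{cones}. For large $k$, Proposition \ref{einstein} provides Einstein metrics with the required curvature, and Proposition \ref{notsym} shows that $Z_k$ is not homotopy equivalent to a closed locally symmetric space.

These metrics satisfy $K\leq K_+/2<0$. Hence the simplicial volume of $Z_k$ is at least a fixed positive multiple of $\vol(\hat g_k)$ (see \cite{Gr}), and it tends to infinity. The $Z_k$ therefore represent infinitely many homotopy types.
\end{proof}

In the K\"ahler case the Einstein equation reduces to a scalar equation with a maximum principle. A collar of fixed width is then enough.

\begin{proof}[Proof of Theorem \ref{kahler}]
Let $q$ be a large prime, and put $p=q+1$, $\alpha=p/q$ and $\zeta=e^{2\pi i/q}$. Choose $\beta\in\mathbb Z[\zeta+\bar\zeta]$ positive with all other conjugates negative. The unitary group of
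$$
|x_1|^2+\dots+|x_n|^2-\beta|x_0|^2
$$
over $\mathbb Z[\zeta]$ acts properly and cocompactly on the ball $\mathbb B\subset\mathbb C^{n-1}\times\mathbb C$. It contains the rotation $\sigma(z,w)=(z,\zeta w)$. The invariant K\"ahler form is $\omega_0=i\p\bar\p\Phi_0$, where
$$
\Phi_0=-\log(1-|z|^2)-\log(1-x),\qquad x=\frac{|w|^2}{1-|z|^2}.
$$
The set $U=\{x<\frac9{10}\}$ is a tube of fixed radius about the mirror $\{w=0\}$.

Let $N$ be a torsion free principal congruence subgroup of sufficiently high level. If $\gamma\in N$ and $\gamma U$ meets $U$, then $\gamma\sigma\gamma^{-1}\sigma^{-1}\in N$ moves some point by a bounded distance. As in Lemma \ref{arith}(2), it is trivial, so $\gamma$ preserves $U$. Thus $U$ projects to an embedded tube about a closed totally geodesic divisor $S\subset\mathbb B/N$, and $\sigma$ rotates the fibers of this tube.

The orbifold $(\mathbb B/N)/\langle\sigma\rangle$ has order $q$ along $S$. Let $Q$ be the complex orbifold obtained by changing this order to $p$. Its uniformizing coordinates along $S$ are $(z,\tilde w)$, with $\tilde w^p=w^q$. Put
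$$
y=x^{1/\alpha}=|\tilde w|^2(1-|z|^2)^{-1/\alpha},
$$
which is a well-defined smooth function on the tube in $Q$. With $\phi$ as in \S2, replace $\Phi_0$ on the tube by
$$
\Phi=-\log(1-|z|^2)-\phi(y)\log(1-y)-(1-\phi(y))\log(1-y^\alpha).
$$
This defines a smooth closed $(1,1)$-form $\omega$ on $Q$, equal to $\omega_0$ outside $\{y<\frac12\}$.

The automorphisms of $\mathbb B$ preserving the mirror are transitive in $z$. They lift locally to the new coordinates and preserve $y$ and $\omega$. Near $\{z=0,\ |\tilde w|^2\leq\frac34\}$, the function $\Phi$ converges smoothly to $-\log(1-|z|^2-|\tilde w|^2)$ as $q\to\infty$. So $\omega$ is K\"ahler for large $q$. Moreover, every point of $Q$ is the center of a holomorphic chart of fixed radius, not necessarily injective, in which $\omega$ differs from the metric of the ball by $o(1)$ in each $C^j$ norm.

It follows that $\omega'=-Ric(\omega)/(n+1)$ differs from $\omega$ by $o(1)$ in the same sense. Consider the equation
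$$
\log\frac{(\omega'+i\p\bar\p\varphi)^n}{\omega^n}-(n+1)\varphi=0.
$$
At $\varphi=0$ the left side is $o(1)$, and its linearization is $\Delta_{\omega'}-(n+1)$. By the maximum principle and the Schauder estimates in our charts, this operator has an inverse $C^{2,1/2}\to C^{4,1/2}$ bounded independently of $q$. The inverse function theorem gives a solution with $\|\varphi\|_{C^{4,1/2}}=o(1)$. Then $\omega'+i\p\bar\p\varphi$ is K\"ahler--Einstein, and its curvature is within $o(1)$ of that of the ball. In particular it is negatively curved, so the universal cover of $Q$ is a manifold \cite{BH}.

Suppose that this cover is biholomorphic to the ball. By the uniqueness of complete K\"ahler--Einstein metrics, $Q$ is then complex hyperbolic. The divisor $S$ is totally geodesic in $Q$, since it is locally the fixed set of an isometry. For a totally geodesic divisor in the ball, the first Chern form of the normal bundle is $-\frac1n$ times that of the canonical bundle of the divisor.

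Let $\nu$ be the normal bundle of $S$ in the underlying complex space, and let $\mathcal K_S$ be the canonical bundle of $S$. Computing $c_1(\nu)$ first from $\mathbb B/N$ and then from $Q$, we find
$$
-\tfrac qn\,c_1(\mathcal K_S)=c_1(\nu)=-\tfrac pn\,c_1(\mathcal K_S)\quad\text{in }H^2(S;\mathbb R).
$$
This is impossible, because $p\neq q$, $\dim S\geq1$ and $\mathcal K_S$ is ample.
\end{proof}

\end{document}
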